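\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\eps}{\varepsilon}

\title{On the absence of clusters and of phase separation in Fermi systems with zero range attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two species of fermions of equal mass with an attractive zero range interaction, and prove that the ground state energy is a convex function of the number of pairs. This holds for the attractive Hubbard model on any graph, with any coupling and external potential, and for the continuum model in one and two dimensions. We also prove that the attractive Hubbard model on $\Z^d$ does not phase separate at zero temperature: at every density the minimal energy is attained by an ergodic state.
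\end{abstract}

\section{Introduction}\label{sec:intro}

This paper deals with two species of fermions which have the same mass and attract each other through a zero range potential. On a lattice this is the attractive Hubbard model, and in the continuum it is the standard model of a two-component Fermi gas. The attraction favours the formation of pairs. We ask whether it can also bind the pairs into larger clusters, or force the gas to separate into a dense and a dilute region. We prove that it can do neither. The basic result is that the ground state energy $E(n)$ of $n$ particles of each species is convex in $n$.

That the pairs form a stable homogeneous gas is a standing assumption in the theory of the crossover from BCS pairing to Bose condensation. It is supported by the Bethe ansatz in one dimension \cite{Yang,LiebWu}, by few-body calculations \cite{Mattis,PSS} and by simulations \cite{MSD}. An argument against phase separation on the square lattice at positive temperature was given in \cite{Su}. The closest rigorous results rest on Lieb's spin reflection positivity \cite{Lieb} and on related positivity arguments \cite{TianTang,Lee}. They bound the energy of an unbalanced system from below by the mean of two balanced energies, which explains the odd-even staggering, but they do not compare three balanced systems. In the continuum, the planar Hamiltonian was constructed in \cite{DFT}, and the lower bounds in \cite{MS1,MS2,GL} concern systems of $N+1$ or $2+2$ particles. We know of no earlier proof of the convexity of $E(n)$, or of the absence of phase separation in the ground state, for a general attractive Hubbard model.

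Convexity in the particle number is not a general property of quantum systems. It can fail for electrons with Coulomb repulsion \cite{DLN}. For planar bosons with zero range attraction, the energy even tends to $-\infty$ exponentially fast \cite{FS}.

Our argument has a formal resemblance to the treatment of impurity bound excitons by Have, Kova\v{r}\'{\i}k, Pedersen and Cornean \cite{HKPC}. They factorize the interaction through the contact set, apply Krein's formula, and use a rank one term to reduce the question of binding to the location of the roots of a scalar equation. We work with the matrix that parametrizes a paired many-body state. Each contact changes this matrix by a rank one term, Krein's formula shows that its real part stays positive, and what remains is a scalar quadratic equation. In the continuum we also use Krein's formula and the Birman-Schwinger principle on the contact planes, as in \cite{HKPC}.

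Several ideas are borrowed. Writing the wave function as a matrix is due to Lieb \cite{Lieb}. The way we use the quadratic equation is a form of the Asano contraction from Lee-Yang theory \cite{Asano,Ruelle,LiebSokal}. Real zeros were used to obtain log-concavity in \cite{HeilmannLieb}. The preservation of zero-free regions by a semigroup, and by rank one updates of a determinant, is central in \cite{BBL} and \cite{MSS}, respectively. Zero-freeness is only a tool here, and our claims concern its consequences for the energy.

Section \ref{sec:results} contains the models and the results, and Section \ref{sec:framework} the notation and two general lemmas. Convexity on a lattice is proved in Section \ref{sec:lattice}, and the absence of phase separation in Section \ref{sec:phase}. The continuum is treated in Section \ref{sec:cont}, and some consequences are derived in Section \ref{sec:cor}.

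\section{The Model and The Main Results}\label{sec:results}

Let $\Lambda$ be a finite or countable set, let $h$ be a bounded self-adjoint operator on $\ell^2(\Lambda)$, and let $(g_x)_{x\in\Lambda}$ be a bounded family of non-negative numbers. With the usual fermionic operators $c_{x\sigma}$, consider
\begin{equation}\label{eq:H}
H=\sum_{x,y}\big(h_{xy}\,c^*_{x\up}c_{y\up}+\overline{h_{xy}}\,c^*_{x\dn}c_{y\dn}\big)-\sum_x g_x\,b_x^*b_x,\qquad b_x:=c_{x\dn}c_{x\up}.
\end{equation}
For real $h$ this is the attractive Hubbard model, and the diagonal of $h$ is an external potential. The particle numbers $N_\up$ and $N_\dn$ are conserved. We write $E(n,n')$ for the bottom of the spectrum in the sector $N_\up=n$, $N_\dn=n'$, and $E(n):=E(n,n)$. Thus $E(0)=0$.

\begin{thm}\label{thm:lattice}
For the operator \eqref{eq:H} and all $1\le n<|\Lambda|$,
\begin{equation}\label{eq:convex}
E(n+1)+E(n-1)\ge 2E(n).
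\end{equation}
\end{thm}

The energy per site in infinite volume is always convex in the density, whether or not phases separate. Hence \eqref{eq:convex} alone does not settle the question of phase separation, and our second result addresses it.

Let $\Lambda=\Z^d$ with any $d\geq 1$, let $h$ be translation invariant and of finite range, and let $g_x=g\ge0$. Denote by $\mathcal S$ the set of translation invariant states on the algebra of canonical anticommutation relations. Its extreme points are called ergodic. They are the homogeneous phases, in which spatial averages do not fluctuate (see \cite{AM} for background). For $\omega\in\mathcal S$ let $e(\omega)$ be the energy per site, and put
\[
\rho_\sigma(\omega):=\omega(c^*_{0\sigma}c_{0\sigma}),\qquad m(\omega):=\omega(b_0).
\]
The ground state energy per site at the pair density $\rho\in[0,1]$ is
\[
e_0(\rho):=\min\{e(\omega):\ \omega\in\mathcal S,\ \rho_\up(\omega)+\rho_\dn(\omega)=2\rho\}.
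\]
We say that the system phase separates at the density $\rho$ if no minimizer is ergodic. This is what happens between the two coexisting densities of a liquid-gas transition.

\begin{thm}\label{thm:phase}
For every $\rho\in[0,1]$ there is an ergodic state $\omega$ with $\rho_\up(\omega)=\rho_\dn(\omega)=\rho$ and $e(\omega)=e_0(\rho)$. It can be chosen so that, whenever $e_0$ is affine on an interval $[\rho_1,\rho_2]$ containing $\rho$,
\begin{equation}\label{eq:m}
|m(\omega)|^2\ge(\rho-\rho_1)(\rho_2-\rho).
\end{equation}
\end{thm}

So if the density jumps as a function of the chemical potential, then every intermediate density is realized by a homogeneous ground state with a pair condensate. For $h=0$ the function $e_0(\rho)=-g\rho$ is affine, and equality holds in \eqref{eq:convex} and, with $[\rho_1,\rho_2]=[0,1]$, in \eqref{eq:m}. Both inequalities are therefore sharp.

The continuum model is formally given by
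\begin{equation}\label{eq:Hc}
H=\sum_{i=1}^n\big(-\Delta_{x_i}+v(x_i)\big)+\sum_{j=1}^n\big(-\Delta_{y_j}+v(y_j)\big)-g\sum_{i,j=1}^n\delta(x_i-y_j).
\end{equation}
It acts on functions in $L^2(\R^{2nd})$ which are antisymmetric in the $x_i$ and in the $y_j$. The potential $v$ is real, locally bounded and bounded from below, and it is added in the form sense. For $d=1$ and $g>0$ the operator is defined by its quadratic form. For $d=2$ we use the renormalized operator of \cite{DFT} with two-body binding energy $E_B>0$, whose resolvent is given in Section \ref{sec:cont}. Again $E(n)$ denotes the bottom of the spectrum.

\begin{thm}\label{thm:cont}
For $d=1$ and $d=2$, the energies of \eqref{eq:Hc} satisfy \eqref{eq:convex} for all $n\ge1$.
\end{thm}

These theorems have the following consequences.

\begin{corollary}\label{cor}
In the settings of Theorems \ref{thm:lattice} and \ref{thm:cont}:
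\begin{enumerate}
\item[(i)] $E(n+n')\ge E(n)+E(n')$, and in particular $E(n)\ge nE(1)$.
\item[(ii)] For every $\theta\in\R$ there is a critical number $n_c\in\{0,1,\dots,\infty\}$ such that $E(n)<E(n-1)+\theta$ if and only if $n\le n_c$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(iii)] For the half-filled repulsive Hubbard model with constant coupling on a finite bipartite graph, with arbitrary Hermitian hopping between the two sublattices, the lowest energy at fixed magnetization is a convex function of the magnetization.
\end{enumerate}
\end{corollary}

Without an external potential, (i) says that no balanced cluster lies below the energy of separated pairs. If the potential describes an impurity and $\theta$ is the energy of a pair at infinity, then (ii) says that the impurity binds successive pairs up to a critical number and none beyond it.

\section{The Framework}\label{sec:framework}

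Let $\hh$ be the one-particle space and $\mathcal F=\bigoplus_n\wedge^n\hh$ the Fock space of one species, with annihilation operators $a(u)$. As in \cite{Lieb}, we identify a wave function of the two species with the Hilbert-Schmidt operator $W$ on $\mathcal F$ that has it as kernel. The scalar product is $\langle W,W'\rangle=\Tr W^*W'$. The sector $(n,n')$ consists of the operators from $\wedge^{n'}\hh$ to $\wedge^n\hh$, and we denote the sector $(n,n)$ by $\mathcal H_n$. The contact operators
\begin{equation}\label{eq:tau}
\tau_uW:=a(u)Wa^*(u),\qquad \tau_u^*W=a^*(u)Wa(u)
\end{equation}
remove and add a pair in the orbital $u\in\hh$.

Suppose that $\dim\hh<\infty$. For a self-adjoint $h$ on $\hh$ and a finite positive measure $\nu$ on the unit sphere of $\hh$, define
\begin{equation}\label{eq:Hnu}
H_\nu W:=d\Gamma(h)W+Wd\Gamma(h)-\int\tau_u^*\tau_uW\,\nu(du),
\end{equation}
where $d\Gamma(h)$ is the second quantization of $h$. For finite $\Lambda$ the operator \eqref{eq:H} is of this form, with $\nu$ giving the mass $g_x$ to the basis vector at $x$.

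For a matrix $A$ on $\hh$ put $\Gamma(A):=\bigoplus_n\wedge^nA$. Regarded as a wave function, this is a paired state of BCS type. We have $\Gamma(A)\Gamma(B)=\Gamma(AB)$ and $\Tr\Gamma(A)=\det(1+A)$, and also
\begin{gather}
\Gamma(A)a^*(u)=a^*(Au)\Gamma(A),\qquad a(u)\Gamma(A)=\Gamma(A)a(A^*u),\label{eq:pull}\\
\Gamma\big(A+|u\rangle\langle u'|\big)=\Gamma(A)+a^*(u)\Gamma(A)a(u').\label{eq:rankone}
\end{gather}
These identities are checked on vectors $v_1\wedge\dots\wedge v_n$. In \eqref{eq:rankone}, all terms with two factors $u$ vanish.

The next lemma is our criterion for convexity. It allows $\dim\hh=\infty$.

\begin{lem}\label{lem:criterion}
Let $w$ be a positive and injective Hilbert-Schmidt operator on $\hh$, and put $\Phi_n:=\wedge^nw\in\mathcal H_n$. For each $n\le\dim\hh$ let $H_n$ be self-adjoint and bounded from below on $\mathcal H_n$, and put $Z_n(t):=\langle\Phi_n,e^{-tH_n}\Phi_n\rangle$. Assume that for all $t>0$:
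\begin{enumerate}
\item[(P)] $e^{-tH_n}$ maps positive semidefinite operators to positive semidefinite operators;
\item[(L)] $Z_n(t)^2\ge Z_{n-1}(t)Z_{n+1}(t)$ for $1\le n<\dim\hh$.
\end{enumerate}
Then $n\mapsto\inf\sigma(H_n)$ is convex.
\end{lem}

\begin{proof}
By the spectral theorem, $-t^{-1}\log Z_n(t)$ converges as $t\to\infty$ to the bottom $\lambda_n$ of the support of the spectral measure of $\Phi_n$. By (L), $\lambda_n$ is convex in $n$. It remains to show that $\lambda_n=\inf\sigma(H_n)$.

Let $X=\Phi_n^{1/2}Y\Phi_n^{1/2}$ with $Y=Y^*$ and $\|Y\|\le1$. Then $\Phi_n\pm X\ge0$, and (P) gives
\[
0\le\langle\Phi_n+X,e^{-tH_n}(\Phi_n-X)\rangle=Z_n(t)-\langle X,e^{-tH_n}X\rangle .
\]
The mixed terms cancel because $\langle X,e^{-tH_n}\Phi_n\rangle$ is real. Hence $X$ lies in the spectral subspace of $[\lambda_n,\infty)$. Since $\Phi_n$ is injective, such $X$ span a dense subspace of $\mathcal H_n$.
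\end{proof}

Both (P) and (L) are preserved under strong convergence of the semigroups. We also need Lieb's inequality, and include its short proof.

\begin{lem}[\cite{Lieb}]\label{lem:lieb}
Let $\dim\hh<\infty$, and let $X_j$ be finitely many number conserving operators on $\mathcal F$. Suppose that
\[
W\mapsto d\Gamma(h)W+Wd\Gamma(h)-\sum_jX_jWX_j^*
\]
is self-adjoint. Then its lowest energies in the sectors satisfy $E(n,n')\ge\frac12(E(n)+E(n'))$.
\end{lem}

\begin{proof}
Take a normalized $W$ in the sector $(n,n')$, with singular value decomposition $W=\sum_is_i|\phi_i\rangle\langle\psi_i|$. Put $W_1=\sum_is_i|\phi_i\rangle\langle\phi_i|$ and $W_2=\sum_is_i|\psi_i\rangle\langle\psi_i|$. These are unit vectors in $\mathcal H_n$ and $\mathcal H_{n'}$. The one-particle energy of $W$ is the mean of those of $W_1$ and $W_2$. For $X=X_j$,
\[
|\langle W,XWX^*\rangle|=\Big|\sum_{i,k}s_is_k\langle\phi_i,X\phi_k\rangle\overline{\langle\psi_i,X\psi_k\rangle}\Big|
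\le\tfrac12\langle W_1,XW_1X^*\rangle+\tfrac12\langle W_2,XW_2X^*\rangle .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:lattice}}\label{sec:lattice}

We assume $\dim\hh<\infty$ until the last paragraph of this section. Let $\Omega$ be the open convex set of matrices $A$ on $\hh$ with $A+A^*>0$. Every $A\in\Omega$ is invertible, and $A^{-1}\in\Omega$. We first compute how a contact acts on a paired state.

\begin{lem}\label{lem:krein}
Let $A\in\Omega$, $\|u\|=1$, $P=|u\rangle\langle u|$ and $\re s\ge0$. Then
\begin{align}
(1+s\tau_u^*)\Gamma(A)&=\Gamma(A+sP),\label{eq:add}\\
(1+s\tau_u)\Gamma(A)&=\big(1+s\langle u,Au\rangle\big)\,\Gamma\big((A^{-1}+sP)^{-1}\big).\label{eq:remove}
\end{align}
The matrices $A+sP$ and $(A^{-1}+sP)^{-1}$ belong to $\Omega$, and $1+s\langle u,Au\rangle\ne0$.
\end{lem}

\begin{proof}
Put $\alpha=\langle u,Au\rangle$. Since $\re\alpha>0$ and $\re s\ge0$, the product $s\alpha$ is not a negative real number. The set $\Omega$ is invariant under inversion and under adding $sP$. This proves the last sentence, and \eqref{eq:add} is a case of \eqref{eq:rankone}.

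By \eqref{eq:pull} and the anticommutation relations,
\[
a(u)\Gamma(A)a^*(u)=a(u)a^*(Au)\Gamma(A)=\alpha\,\Gamma(A)-a^*(Au)\Gamma(A)a(A^*u).
\]
Using \eqref{eq:rankone} again, we find
\[
(1+s\tau_u)\Gamma(A)=(1+s\alpha)\,\Gamma\Big(A-\frac{s}{1+s\alpha}|Au\rangle\langle A^*u|\Big).
\]
By Krein's formula for a rank one perturbation, the argument of $\Gamma$ equals $(A^{-1}+sP)^{-1}$.
\end{proof}

For an operator $W$ on $\mathcal F$ define the polynomial
\[
f_W(A):=\Tr\big(\Gamma(A)W\big).
\]
We call $W$ \emph{zero-free} if $f_W$ has no zeros in $\Omega$.

For $B\in\Omega$ the operator $\Gamma(B)$ is zero-free. Indeed,
\[
f_{\Gamma(B)}(A)=\det(1+AB)=\det A\,\det(A^{-1}+B),
\]
and $A^{-1}+B\in\Omega$. Moreover, if $W$ is zero-free and $M$ is invertible, then $\Gamma(M)W\Gamma(M)^*$ is zero-free, because its polynomial is $f_W(M^*AM)$ and $M^*\Omega M=\Omega$. The main step is that an attractive contact has the same property.

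\begin{prop}\label{prop:contact}
If $W$ is zero-free, $\|u\|=1$ and $\gamma\ge0$, then $(1+\gamma\tau_u^*\tau_u)W$ is zero-free.
\end{prop}

\begin{proof}
We drop the index $u$. By cyclicity of the trace, $\Tr(Y\,\tau W)=\Tr((\tau^*Y)W)$, and the same holds with $\tau$ and $\tau^*$ interchanged. For $\re s\ge0$, Lemma \ref{lem:krein} therefore gives
\begin{align*}
f_{(1+s\tau)W}(A)&=f_W(A+sP),\\
f_{(1+s\tau^*)W}(A)&=(1+s\langle u,Au\rangle)\,f_W\big((A^{-1}+sP)^{-1}\big).
\end{align*}
So both $1+s\tau$ and $1+s\tau^*$ map zero-free operators to zero-free operators.

Fix $A\in\Omega$. It follows that the scalar equation
\begin{equation}\label{eq:scalar}
f_{(1+s\tau^*)(1+s\tau)W}(A)=p_0+p_1s+p_2s^2=0
\end{equation}
has no solution with $\re s\ge0$. Here $p_0=f_W(A)\neq0$ and $p_2=f_{\tau^*\tau W}(A)$. We have to show that $p_0+\gamma p_2\ne0$, which is clear if $p_2=0$. Otherwise $p_0/p_2=(-s_1)(-s_2)$, where $s_1,s_2$ are the roots of \eqref{eq:scalar}. Both factors have their argument in $(-\pi/2,\pi/2)$. Hence $p_0/p_2\notin(-\infty,0]$, and so $p_0/p_2\neq-\gamma$.
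\end{proof}

\begin{prop}\label{prop:PL}
For every $H_\nu$ of the form \eqref{eq:Hnu} and every positive definite $w$, the restrictions of $H_\nu$ to the spaces $\mathcal H_n$ satisfy (P) and (L).
\end{prop}

\begin{proof}
By continuity we may assume that $\nu$ has finitely many atoms $u_j$, with masses $\gamma_j$. Let $H_0$ be the operator with $\nu=0$, so that $e^{-tH_0}W=\Gamma(e^{-th})W\Gamma(e^{-th})$. The Lie product formula reads
\begin{equation}\label{eq:lie}
e^{-tH_\nu}=\lim_{k\to\infty}\Big[e^{-tH_0/k}\prod_j\Big(1+\frac{t\gamma_j}{k}\,\tau_{u_j}^*\tau_{u_j}\Big)\Big]^k .
\end{equation}
Each factor maps positive semidefinite operators to positive semidefinite operators, which proves (P).

Each factor also preserves zero-freeness. Let $\re\zeta>0$ and $W:=e^{-tH_\nu}\Gamma(\zeta w)$. By \eqref{eq:lie}, $f_W$ is a locally uniform limit of polynomials without zeros in $\Omega$. It does not vanish identically, since
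\[
f_W(\bar\zeta w)=\langle\Gamma(\zeta w),e^{-tH_\nu}\Gamma(\zeta w)\rangle>0 .
\]
By Hurwitz's theorem $W$ is zero-free. In particular
\[
0\ne f_W(\zeta w)=\sum_n\zeta^{2n}Z_n(t).
\]
As $\zeta$ runs through the open right half-plane, $\zeta^2$ runs through $\C\setminus(-\infty,0]$. Thus the polynomial $\sum_nZ_n(t)z^n$ has only real zeros. Its coefficients are positive, so by Newton's inequalities they form a log-concave sequence. This is (L).
\end{proof}

Proposition \ref{prop:PL} and Lemma \ref{lem:criterion} prove \eqref{eq:convex} for every $H_\nu$, and hence for finite $\Lambda$. If $\Lambda$ is infinite, we exhaust it by finite sets and restrict $h$ and $g$ to them. The operator \eqref{eq:H} is bounded in each sector, and finitely supported wave functions are dense. By the variational principle the finite volume energies converge to $E(n)$, and \eqref{eq:convex} passes to the limit. \qed

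\section{Proof of Theorem \ref{thm:phase}}\label{sec:phase}

The idea is to add a weak mean field attraction which rewards a spread in the density, and which is nevertheless of the form \eqref{eq:Hnu}. Convexity of the perturbed energy then shows that a single phase does at least as well as any mixture.

Let $\Lambda=\{1,\dots,\ell\}^d$ and $L=\ell^d$. Let $H_\Lambda$ be the operator \eqref{eq:H} restricted to $\Lambda$, and put $\eta:=\sum_{x\in\Lambda}b_x$. For $\eps>0$ define
\begin{equation}\label{eq:Heps}
H^\eps:=H_\Lambda-\frac{\eps}{L}\Big(\eta^*\eta+\frac{N_\up^2+N_\dn^2}{2}\Big).
\end{equation}
Let $E^\eps(n)$ be its lowest energy in $\mathcal H_n$, and extend $E^\eps$ to $[0,L]$ by linear interpolation.

\begin{lem}\label{lem:meanfield}
The function $E^\eps$ is convex, and $H^\eps\ge E^\eps\big((N_\up+N_\dn)/2\big)$.
\end{lem}

\begin{proof}
For the uniform probability measure on the unit sphere of $\C^L$,
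\[
\int u_x\bar u_yu_{x'}\bar u_{y'}\,du=\frac{\delta_{xy}\delta_{x'y'}+\delta_{xy'}\delta_{x'y}}{L(L+1)} .
\]
Write $a_x$ for the annihilation operator at $x$, and $N=\sum_xa_x^*a_x$. Then
\[
L(L+1)\int\tau_u^*\tau_uW\,du=NWN+\sum_{x,y}a_x^*a_yWa_y^*a_x .
\]
The last sum represents $\sum_{x,y}c^*_{x\up}c_{y\up}c^*_{x\dn}c_{y\dn}=\eta^*\eta$, and $NWN=n^2W$ on $\mathcal H_n$. On every $\mathcal H_n$, the operator $H^\eps$ therefore agrees with the $H_\nu$ obtained by adding $\eps(L+1)\,du$ to the measure of $H_\Lambda$. By Section \ref{sec:lattice}, $E^\eps$ is convex.

Lemma \ref{lem:lieb} applies to $H_\Lambda-\eps\eta^*\eta/L$, whose lowest energy in $\mathcal H_n$ is $E^\eps(n)+\eps n^2/L$. Hence in the sector $(n,n')$ we have
\[
H^\eps\ge\tfrac12\big(E^\eps(n)+E^\eps(n')\big)\ge E^\eps\big((n+n')/2\big).\qedhere
\]
\end{proof}

Consider the affine and weak-$*$ continuous map
\[
\mathcal S\ni\omega\mapsto k(\omega):=(e,\rho_\up,\rho_\dn,\re m,\im m)(\omega)\in\R^5 .
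\]
Its range $\mathcal K$ is compact and convex. We regard $e,\rho_\sigma,m$ as coordinates on $\mathcal K$, and put
\[
q:=\tfrac12(\rho_\up^2+\rho_\dn^2)+|m|^2,\qquad \mathcal K_\rho:=\{k\in\mathcal K:\rho_\up=\rho_\dn=\rho\}.
\]
The set $\mathcal K_\rho$ is compact, and it is non-empty since it contains the image of a product state. The following bound is a standard mean field argument, in the spirit of \cite{RW}.

\begin{lem}\label{lem:lower}
For every $\rho\in[0,1]$ we have $\displaystyle\liminf_{\ell\to\infty}L^{-1}E^\eps(\rho L)\ge\min_{\mathcal K_\rho}(e-\eps q)$.
\end{lem}

\begin{proof}
The five self-adjoint operators
\[
\mathbf X_\ell:=L^{-1}(H_\Lambda,N_\up,N_\dn,\re\eta,\im\eta)
\]
are uniformly bounded. They are averages of even terms of finite range, so their commutators have norm $O(1/L)$. They thus define five commuting elements $\mathbf X$ in the $C^*$-algebra of bounded sequences of operators modulo null sequences. Let $\Sigma\subset\R^5$ be their joint spectrum.

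We claim that $\Sigma\subset\mathcal K$. Given states $\sigma_\ell$ on the boxes, extend them to $\Z^d$ and average them over the translations by $x\in\Lambda$. Every weak-$*$ limit point of these averages is translation invariant, and boundary terms contribute $O(1/\ell)$. Hence all limit points of $\sigma_\ell(\mathbf X_\ell)$ lie in $\mathcal K$. Applying this to ground states of $\varphi(\mathbf X_\ell)$, we obtain $\varphi(\mathbf X)\ge\min_{\mathcal K}\varphi$ for every linear form $\varphi$ on $\R^5$. Since $\mathcal K$ is closed and convex, the claim follows.

Now let $n_\ell$ be integers with $n_\ell/L\to\rho$, and let $\sigma_\ell$ be a ground state of $H^\eps$ in $\mathcal H_{n_\ell}$. Choose a subsequence along which $E^\eps(n_\ell)/L$ tends to its lower limit. A weak-$*$ limit point of this subsequence is a state on the quotient algebra, and so it defines a probability measure $\pi$ on $\Sigma$. The particle numbers are sharp in $\sigma_\ell$, hence $\pi$ is supported in $\mathcal K_\rho$. The sequence $H^\eps/L$ represents $(e-\eps q)(\mathbf X)$. Therefore
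\[
\liminf_{\ell\to\infty}L^{-1}E^\eps(n_\ell)=\int(e-\eps q)\,d\pi\ge\min_{\mathcal K_\rho}(e-\eps q).
\]
We apply this to $n_\ell=\lfloor\rho L\rfloor$ and to $n_\ell=\lceil\rho L\rceil$, and interpolate.
\end{proof}

We can now finish the proof. Fix $\rho$, and let $k_\eps$ minimize $e-\eps q$ on $\mathcal K_\rho$. Let $k_*\in\mathcal K_\rho$ be a limit point of $k_\eps$ as $\eps\downarrow0$.

Let $\omega=\sum_ip_i\omega_i$ be any finite convex combination of states in $\mathcal S$ such that
\begin{equation}\label{eq:mixture}
\rho_\up(\omega)+\rho_\dn(\omega)=2\rho,\qquad e(\omega)=e_0(\rho).
\end{equation}
We use Lemma \ref{lem:meanfield} and Jensen's inequality, and then the Cauchy-Schwarz inequality in each $\omega_i$. This gives
\[
E^\eps(\rho L)\le\omega(H^\eps)\le\omega(H_\Lambda)-\eps L\sum_ip_i\,q(k(\omega_i)).
\]
Dividing by $L$ and using Lemma \ref{lem:lower}, we get
\[
e(k_\eps)-\eps q(k_\eps)\le e_0(\rho)-\eps\sum_ip_i\,q(k(\omega_i)).
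\]
On the other hand, $e(k_\eps)\ge e_0(\rho)$ by the definition of $e_0$. Thus $e(k_\eps)\to e_0(\rho)$ and $q(k_\eps)\ge\sum_ip_i\,q(k(\omega_i))$. We conclude that
\begin{equation}\label{eq:key}
e(k_*)=e_0(\rho),\qquad q(k_*)\ge\sum_ip_i\,q(k(\omega_i))
\end{equation}
for every combination satisfying \eqref{eq:mixture}.

Suppose that $k_*=\frac12(k_1+k_2)$ with $k_1,k_2\in\mathcal K$. Then \eqref{eq:key} applies to this decomposition. Since $q$ is strictly convex in $(\rho_\up,\rho_\dn,m)$, these coordinates agree for $k_1$, $k_2$ and $k_*$. It follows that $e(k_1),e(k_2)\ge e_0(\rho)$, and so $k_1=k_2$. Hence $k_*$ is an extreme point of $\mathcal K$. Its preimage is a non-empty closed face of $\mathcal S$. By the Krein-Milman theorem this face contains an extreme point of $\mathcal S$, which is the required ergodic state.

Finally, let $e_0$ be affine on $[\rho_1,\rho_2]$, and write $\rho=p_1\rho_1+p_2\rho_2$ as a convex combination. Let $\omega_i$ be a minimizer at the density $\rho_i$. Then \eqref{eq:mixture} holds and $q(k(\omega_i))\ge\rho_i^2$. So \eqref{eq:key} gives
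\[
|m(k_*)|^2\ge p_1\rho_1^2+p_2\rho_2^2-\rho^2=(\rho-\rho_1)(\rho_2-\rho),
\]
which is \eqref{eq:m}. \qed

\section{Proof of Theorem \ref{thm:cont}}\label{sec:cont}

Here $\hh=L^2(\R^d)$, and we fix any $w$ as in Lemma \ref{lem:criterion}. We verify (P) and (L) by taking strong limits. The regularization has to keep the form \eqref{eq:Hnu}, so we smear the two particles rather than the potential.

Let $\tau_{ij}$ be the restriction to the plane $x_i=y_j$, with Lebesgue measure in the common variable. For $\delta>0$ put
\[
\tau_{ij,\delta}:=\tau_{ij}\,e^{\delta(\Delta_{x_i}+\Delta_{y_j})}.
\]
Let $\tau$ and $\tau_\delta$ be the columns formed by these $n^2$ operators. With $T:=-\Delta$ on $\R^{2nd}$ and $g_\delta>0$, define
\[
H_\delta:=T-g_\delta\,\tau_\delta^*\tau_\delta,\qquad V:=\sum_iv(x_i)+\sum_jv(y_j).
\]
In Steps 1 and 2 we assume that $v$ is bounded.

\medskip
\noindent\textbf{Step 1.} \emph{The operators $H_\delta+V$ satisfy (P) and (L).} Let $u_x$ be the heat kernel at time $\delta$ centred at $x$. In the notation \eqref{eq:tau}, the bounded operator $\tau_\delta^*\tau_\delta$ acts on $\mathcal H_n$ as $\int\tau_{u_x}^*\tau_{u_x}\,dx$.

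Choose increasing finite dimensional spaces $\hh_k$, spanned by real functions, whose union is dense in $H^1(\R^d)$. Let $\Pi_k$ be the orthogonal projections onto them. Restricting the quadratic form of $H_\delta+V$ to wave functions built from $\hh_k$ replaces $u_x$ by $\Pi_ku_x$. The function $x\mapsto\|\Pi_ku_x\|^2$ is bounded and integrable, so the restriction is an operator of the form \eqref{eq:Hnu}. Proposition \ref{prop:PL} applies to it, with $\Pi_kw\Pi_k$ in place of $w$.

The union of these subspaces is a form core. By monotone convergence of forms \cite{Simon}, the restricted semigroups, extended by zero, converge strongly to that of $H_\delta+V$. This proves the claim.

\medskip
\noindent\textbf{Step 2.} \emph{Removal of the cutoff.} All operators commute with permutations within each species, so we may work on the whole of $L^2(\R^{2nd})$. For $\lambda>0$ put
\[
R_0:=(T+\lambda)^{-1},\qquad G_\delta:=g_\delta^{-1}-\tau_\delta R_0\tau_\delta^*.
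\]
If $G_\delta$ is bounded from below by a positive constant, then $H_\delta>-\lambda$ by the Birman-Schwinger principle, and Krein's formula gives
\begin{equation}\label{eq:kreinres}
(H_\delta+\lambda)^{-1}=R_0+(\tau_\delta R_0)^*\,G_\delta^{-1}\,\tau_\delta R_0 .
\end{equation}

For $d=1$ we take $g_\delta=g$. By the trace theorem, $\tau_\delta R_0^{1/2}\to\tau R_0^{1/2}$ in norm as $\delta\downarrow0$, and $\|\tau R_0^{1/2}\|\to0$ as $\lambda\to\infty$. For large $\lambda$, \eqref{eq:kreinres} therefore converges to the resolvent of \eqref{eq:Hc} with $v=0$.

For $d=2$ we take
\[
g_\delta^{-1}:=\frac1{8\pi}\int_0^\infty\frac{e^{-tE_B}}{t+2\delta}\,dt .
\]
The operator $\tau R_0^{3/4}$ is bounded, so $\tau_\delta R_0\to\tau R_0$ in norm. Write $G_\delta=D_\delta-O_\delta$, where $D_\delta$ is the diagonal part with respect to the pairs $(i,j)$.

Let $Q$ be the total momentum of a given pair, and let $K$ be the sum of the squared momenta of the other particles. A Gaussian integration shows that the corresponding entry of $D_\delta$ is multiplication in Fourier space by
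\[
\frac1{8\pi}\int_0^\infty\frac{e^{-tE_B}-e^{-\delta Q^2}e^{-t(Q^2/2+K+\lambda)}}{t+2\delta}\,dt .
\]
As $\delta\downarrow0$, this function converges pointwise to
\[
D:=\frac1{8\pi}\log\frac{Q^2/2+K+\lambda}{E_B}.
\]
It is bounded from below by its value at $Q=0$, $K=0$, which tends to $(8\pi)^{-1}\log(\lambda/E_B)$.

The entry of $O_\delta$ between two different pairs has the sesquilinear form
\[
(\xi,\xi')\mapsto\frac1{(2\pi)^2}\int_{\R^{4n}}\frac{\overline{\hat\xi(\pi_{ij}\mathbf p)}\,\hat\xi'(\pi_{kl}\mathbf p)}{|\mathbf p|^2+\lambda}\,\chi_\delta(\mathbf p)\,d\mathbf p .
\]
Here $\pi_{ij}$ replaces the two momenta of the pair $(i,j)$ by their sum, $0\le\chi_\delta\le1$, and $\chi_\delta\to1$ pointwise. We bound this form as in \cite{DFT}, distinguishing two cases.
\begin{itemize}
\item If the pairs share a particle, we fix the total momentum of the three particles and let $p,p'$ be the momenta of the two unshared ones.
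\item If the pairs are disjoint, we fix both pair momenta and let $p,p'$ be the two relative momenta.
\end{itemize}
In both cases we also fix all remaining momenta. Then $\hat\xi$ depends on only one of the variables $p,p'$, and $\hat\xi'$ only on the other. The denominator is at least $p^2+p'^2$. The kernel $(p^2+p'^2)^{-1}$ defines a bounded operator on $L^2(\R^2)$ by the Schur test, since
\[
\int_{\R^2}\frac{dp'}{|p'|\,(p^2+p'^2)}=\frac{\pi^2}{|p|}.
\]
Hence $\|O_\delta\|\le C_n$, uniformly in $\delta$ and $\lambda$. By dominated convergence, $O_\delta$ converges strongly to the operator $O$ obtained by setting $\chi_\delta=1$.

Choose $\lambda$ so large that $D_\delta\ge2C_n+1$ for all small $\delta$. Then $G_\delta\ge1$, and the Neumann series shows that $G_\delta^{-1}\to(D-O)^{-1}$ strongly. So \eqref{eq:kreinres} converges strongly to
\begin{equation}\label{eq:TMS}
R_0+(\tau R_0)^*(D-O)^{-1}\tau R_0 .
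\end{equation}
This is the resolvent at $-\lambda$ of the planar zero range Hamiltonian with $v=0$.

In both dimensions we have, for each $n$, strong resolvent convergence and a lower bound which is uniform in $\delta$. These persist when the bounded operator $V$ is added. Thus the semigroups converge strongly, and (P) and (L) hold for \eqref{eq:Hc} with bounded $v$.

\medskip
\noindent\textbf{Step 3.} \emph{General potentials.} For $v=0$ the resolvent of $H$ dominates $R_0$, so the form domain of $H$ contains $H^1(\R^{2nd})$. The form sum with $V$ is therefore densely defined, and it is closed. It is the increasing limit of the forms with the bounded potentials $\min(v,k)$. By \cite{Simon} the semigroups converge strongly as $k\to\infty$. Hence (P) and (L) hold, and Lemma \ref{lem:criterion} gives \eqref{eq:convex}. \qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

By \eqref{eq:convex}, the addition energies $\mu_n:=E(n)-E(n-1)$ are non-decreasing. This proves (ii), with $n_c$ equal to the number of indices $n$ for which $\mu_n<\theta$. It also proves (i), since
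\[
E(n+n')-E(n)=\sum_{j=1}^{n'}\mu_{n+j}\ge\sum_{j=1}^{n'}\mu_j=E(n').
\]

For (iii), consider the operator
\[
\sum_{x,y,\sigma}h_{xy}\,c^*_{x\sigma}c_{y\sigma}+U\sum_xb_x^*b_x,\qquad U\ge0 .
\]
Let $s_x=\pm1$ on the two sublattices, so that $h_{xy}=0$ unless $s_xs_y=-1$. The particle-hole transformation $c_{x\dn}\mapsto s_xc_{x\dn}^*$ turns this operator into $H+UN_\up$, where $H$ is \eqref{eq:H} with $g_x=U$. It maps the sector $(n,|\Lambda|-n)$ to the sector $(n,n)$. The lowest energy at half filling and magnetization $n-|\Lambda|/2$ is therefore $E(n)+Un$, which is convex in $n$. \qed

\section{Conclusions}

For fermions of equal mass with a zero range attraction, the ground state energy is convex in the number of pairs. This holds on every lattice and in the one- and two-dimensional continuum, in the presence of an external potential. On $\Z^d$ there is a homogeneous ground state at every density, for every coupling.

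Two questions are not settled here. First, we have not proved that $e_0$ is strictly convex for the nearest neighbour model. We have only shown that an affine piece would have to consist of homogeneous states with a condensate. Second, we have not removed the cutoff in the three-dimensional continuum. Step 1 of Section \ref{sec:cont} is valid in every dimension and for every $g_\delta$, so any limit of the regularized energies is convex, but we have not shown that this limit exists. Unequal masses and positive temperatures also lie outside the present argument.

\end{document}
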